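\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb}

\makeatletter
\let\c@equation=\c@subsection
\makeatother
\renewcommand{\theequation}{\thesubsection}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\Mbar}{\overline{\mathcal{M}}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\pr}{pr}

\begin{document}

\title{Rational equivalence on $\Mbar_{g,n}$ and the stable Chow motive}
\author{Claude}
\date{Autonomous unpublished manuscript}

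\begin{abstract}
We calculate the direct limit of the Chow motives of the moduli spaces
$\Mbar_{g,n}$ under the maps which attach an elliptic curve at a marked
point. In particular, all points of $\Mbar_{g,n}$ become rationally
equivalent after a bounded number of elliptic curves have been attached.
\end{abstract}

\maketitle

Let $\Mbar_{g,1+n}$ be the moduli space of stable curves with marked points
$p,1,\dots,n$, over an algebraically closed field of any characteristic.
Attaching a fixed two-pointed curve of genus $1$ at $p$ defines a map
$$
\sigma:\Mbar_{g,1+n}\to\Mbar_{g+1,1+n} .
$$
Our main result, Theorem \ref{main}, determines the direct limit under
$\sigma_*$ of the rational Chow groups of these spaces, in every dimension,
and more generally of their Chow motives. The answer is a sum over graphs
with one vertex of infinite genus. This vertex contributes only the Tate
motives dual to monomials in the classes $\kappa_j$ and $\psi_i$.

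The first two cases show the shape of the answer:
\begin{align*}
\varinjlim_g A_0(\Mbar_{g,1+n}) &\cong \Q , \\
\varinjlim_g A_1(\Mbar_{g,1}) &\cong \Q\oplus\Q\oplus
\bigoplus_{i\ge1}A_0(\Mbar_{i,1}) .
\end{align*}
The two copies of $\Q$ record the degrees of a $1$-cycle on $\kappa_1$ and
on the divisor of irreducible nodal curves. The first formula contrasts with
the situation in fixed genus. Over $\mathbb{C}$, the cusp form of weight
$12$ gives a holomorphic form on $\Mbar_{1,11}$, so $A_0(\Mbar_{1,11})$ is
infinite-dimensional by Roitman's theorem \cite{Roitman}. Pandharipande and
Schmitt \cite{PS} study which curves define tautological $0$-cycles. We find
that every pointed stable curve does so once enough elliptic curves are
attached to it.

Deciding whether a homology between cycles on $\Mbar_{g,n}$ comes from a
rational equivalence is already delicate in low genus. Getzler
\cite{Getzler} raised the question for his relation on $\Mbar_{1,4}$, and
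Pandharipande \cite{Pandharipande} answered it positively. On the other
hand, the relation recently found in the homology of $\Mbar_{2,14}$ is
expected to fail in the Chow group \cite{CKPPPS}. We refer to Larson
\cite{Larson} for a survey of the Chow groups which have been calculated.

In cohomology, the limit of large genus is well understood, by Harer's
stability theorem \cite{Harer}, the proof of Mumford's conjecture
\cite{Mumford} by Madsen and Weiss \cite{MW}, and the work of Looijenga
\cite{Looijenga} on marked points and of Pikaart \cite{Pikaart} on the
compactification. (Proofs of Mumford's conjecture by means of Hurwitz spaces
are given in \cite{Bianchi,DP}.) Theorem \ref{main} lifts this description
to Chow motives. In general, the passage from cohomology to rational
equivalence is the subject of the conjectures of Bloch and Beilinson. Our
proof uses neither these conjectures nor the topological theorems.

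Two ideas are involved. The first is that a curve of genus $g$ becomes a
member of a linear system on $\PP^1\times\PP^1$ once suitable pairs of its
points are identified. The second is that the effect of identifying pairs of
points depends \emph{polynomially} on the rational equivalence class of the
cycle of pairs; this follows from the nilpotence theorem of Voevodsky
\cite{Voevodsky} and Voisin \cite{Voisin}. We may therefore extrapolate to
the case in which no points are identified at all. The error terms come from
cusps, triple points and tacnodes, the three degenerations studied by Diaz
and Harris \cite{DH}, and they give rise to the classes $\kappa_j$. This
argument occupies Sections 3--5. The sum over graphs follows Pikaart's
partition of $\Mbar_{g,n}$, and the use of Euler classes in Section 6
follows Pikaart and Atiyah--Bott \cite{AB}.

The result concerns the limit. We do not prove that the Chow groups
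stabilize in any range, and we make no attempt to estimate the number of
elliptic curves required.

\subsection*{Conventions}
All stacks are Deligne--Mumford quotient stacks of finite type over the
ground field, and $A(X)$ denotes the total Chow group with rational
coefficients \cite{Vistoli,EG}. The letter $T$ stands for an arbitrary
smooth proper stack, which plays the role of a parameter. A map and its
product with the identity of $T$ have the same name, and we often omit
pullbacks along projections from the notation.

\section{The invariants of a cycle}

Fix a smooth curve $E\in\CM_{1,2}$. The map $\sigma$ glues the first point
of $E$ to $p$, and the second becomes the new point $p$. Since
$A_0(\Mbar_{1,2})=\Q$, any other point of $\Mbar_{1,2}$ induces the same
maps on Chow groups.

A stable graph $G$ has a gluing map $\xi_G$, whose source $\Mbar_G$ is the
product of the moduli spaces of its vertices. We will make repeated use of
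the following \emph{intersection formula} (Graber--Pandharipande \cite{GP},
Appendix A). The class $\xi_{G'}^*\xi_{G*}y$ is a sum over isomorphism
classes of stable graphs $H$ equipped with contractions to $G$ and $G'$,
such that each edge of $H$ survives in at least one of them. The term
attached to $H$ is obtained by pulling $y$ back to $\Mbar_H$, multiplying by
$-\psi-\psi'$ for each edge which survives in both, and pushing forward to
$\Mbar_{G'}$. Here $\psi$ and $\psi'$ are the cotangent classes of the two
flags of the edge.

\begin{definition}
A \emph{rooted graph} $\Gamma$ is a connected graph with tails
$p,1,\dots,n$ in which the vertex carrying $p$, called the root, meets every
edge. Each other vertex $v$ has a genus $g(v)$ and is stable. The root is
given no genus.
\end{definition}

Let $e(\Gamma)$ be the number of edges, let $m=m(\Gamma)$ be the number of
flags other than $p$ at the root, and let $T_\Gamma$ be the product of the
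spaces $\Mbar_{g(v),n(v)}$ over the other vertices. We say that $\Gamma$
\emph{occurs} in genus $g$ if it becomes a stable graph of genus $g$ when
the root is given a suitable genus $g_0$. It then has a gluing map
$$
\xi_\Gamma:\Mbar_{g_0,1+m}\times T_\Gamma\to\Mbar_{g,1+n} .
$$
The \emph{depth} of $\Gamma$ is
$$
e(\Gamma)+\dim T_\Gamma=\dim\Mbar_{g,1+n}-\dim\Mbar_{g_0,1+m} .
$$
There are finitely many rooted graphs of each depth.

\begin{lemma} \label{shift}
Let $z\in A(\Mbar_{g,1+n}\times T)$. If $\Gamma$ occurs in genus $g$, then
$$
\xi_\Gamma^*\sigma_*z=\sigma_*\xi_\Gamma^*z ,
$$
where on the right $\sigma$ acts at the root. If $\Gamma$ first occurs in
genus $g+1$, then $\xi_\Gamma^*\sigma_*z=0$, with one exception: for the
one-edge graph $G$ with $T_G=\Mbar_{g,1+n}$, we obtain $-[E]\times\psi_pz$.
\end{lemma}
\begin{proof}
Apply the intersection formula to $\sigma_*z=\xi_{G*}([E]\times z)$. Since
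$[E]$ vanishes on the boundary of $\Mbar_{1,2}$, a graph $H$ contributes
only if $p$ lies on a vertex of genus $1$ and valence $2$. If the edge at
this vertex survives in $\Gamma$, then $\Gamma=H=G$, and we obtain the
exceptional term. Otherwise, $H$ is obtained from $\Gamma$ by splitting this
vertex off the root. This is possible exactly when $\Gamma$ occurs in genus
$g$, and the resulting term is $\sigma_*\xi_\Gamma^*z$.
\end{proof}

Let $R_m=\Q[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_m]$; note that
$\psi_p$ is not among the generators. It maps to $A(\Mbar_{g,1+m})$, where
$\kappa_j$ is the push-forward of the $(j+1)$st power of the cotangent class
at an additional point. These classes are additive under gluing, so
$\sigma^*\mu=\mu$ for $\mu\in R_m$. Let $V_m(T)$ be the space of linear maps
$R_m\to A(T)$ which vanish in large degree. A cycle
$y\in A(\Mbar_{g,1+m}\times T)$ determines an element
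$$
\textstyle\int y\in V_m(T) , \qquad \mu\mapsto\pr_{T*}(\mu\cdot y) ,
$$
and $\int\sigma_*y=\int y$. For $z\in A(\Mbar_{g,1+n}\times T)$, put
$$
\textstyle I_\Gamma(z)=\int\xi_\Gamma^*\sigma^h_*z\in
V_{m(\Gamma)}(T_\Gamma\times T)^{\Aut(\Gamma)} , \qquad h\gg0 .
$$
By Lemma \ref{shift}, this is independent of $h$. Since $\psi_p\sigma_*z=0$,
the only invariants which can be non-zero are those of the graphs occurring
in genus $g$, together with the cycle $-\psi_pz$.

\begin{theorem} \label{main}
The invariants $I_\Gamma$ define an isomorphism
$$
I:\varinjlim_g A(\Mbar_{g,1+n}\times T)\longrightarrow
\bigoplus_\Gamma V_{m(\Gamma)}(T_\Gamma\times T)^{\Aut(\Gamma)} ,
$$
where the sum is over isomorphism classes of rooted graphs. Moreover, there
is an integer $h$, depending on $g$ and $n$ but not on $T$, such that
$\sigma^h_*z=0$ for all $z\in A(\Mbar_{g,1+n}\times T)$ with $I(z)=0$.
\end{theorem}

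The proof is completed in Section 6. Write $M(X)$ for the covariant Chow
motive of $X$, and $\mathbb{L}$ for the Lefschetz motive.

\begin{corollary} \label{motive}
There is an isomorphism of ind-objects in the category of Chow motives
$$
\varinjlim_g M(\Mbar_{g,1+n})\cong\bigoplus_\Gamma\Bigl(\bigoplus_\mu
M(T_\Gamma)\otimes\mathbb{L}^{e(\Gamma)+\deg\mu}\Bigr)^{\Aut(\Gamma)} ,
$$
where $\mu$ ranges over the monomials of $R_{m(\Gamma)}$.
\end{corollary}
\begin{proof}
The invariants $I_\Gamma$ are given by correspondences, so they define a
morphism of ind-objects. By Theorem \ref{main}, it induces a bijection on
morphisms from $M(T)\otimes\mathbb{L}^i$ for all $T$ and $i$. Now apply
Yoneda's lemma.
\end{proof}

\begin{corollary}
For $h$ sufficiently large, all points in the image of
$\sigma^h:\Mbar_{g,1+n}\to\Mbar_{g+h,1+n}$ have the same class in
$A_0(\Mbar_{g+h,1+n})$. Every numerically trivial $1$-cycle on
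$\Mbar_{g,1+n}$ becomes algebraically trivial after applying a power of
$\sigma_*$.
\end{corollary}
\begin{proof}
The only invariant of a $0$-cycle is its degree. The invariants of a
numerically trivial $1$-cycle are $0$-cycles of degree $0$ on the connected
stacks $T_\Gamma$. These are algebraically trivial, and by Corollary
\ref{motive}, the inverse of $I$ is given by correspondences.
\end{proof}

\section{Admissible cycles}

We say that a cycle on $\Mbar_{g,1+m}\times T$ \emph{vanishes on the
boundary} if its pullback by $\xi_G$ is zero for every stable graph $G$ with
one edge. It is \emph{admissible} if in addition it is killed by $\psi_p$.

Suppose that a cycle $y$ on $\Mbar_G$ vanishes on the boundary of each
factor, and is killed by $\psi+\psi'$ for each edge of $G$. Then every term
of the intersection formula is zero, so $\xi_{G*}y$ vanishes on the
boundary. In particular, $\sigma_*$ preserves admissible cycles. Likewise,
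two admissible cycles have an admissible product, obtained by attaching
their points $p$ to a three-pointed rational curve whose third point is the
new $p$.

\begin{lemma} \label{generators}
For each $j\ge0$, there are admissible cycles $e_j\in A_j(\Mbar_{g,1})$ and
$f_j\in A_j(\Mbar_{g,1+1})$, for some $g$, such that $\kappa_je_j$ and
$\psi_1^jf_j$ have non-zero degree.
\end{lemma}
\begin{proof}
Given $e_j$, put $f_j=\psi_1\cdot\pi^*e_j$, where $\pi$ forgets the point
$1$. The only boundary divisor of $\Mbar_{g,1+1}$ which does not lie over
the boundary of $\Mbar_{g,1}$ is the section of $\pi$. Its class is
$\psi_p-\pi^*\psi_p$, and $\psi_1$ vanishes on it. Thus $f_j$ is admissible,
and $\deg\psi_1^jf_j=\deg\kappa_je_j$.

Take $e_0$ to be a point of $\CM_{1,1}$. For $j\ge1$, consider the $j$-cycle
$$
\theta=\lambda_{j+2}\lambda_{j+1}(\psi-c\,\pi^*\kappa_1)
$$
on $\Mbar_{j+2,1}$, where $\pi$ is the map to $\Mbar_{j+2}$ and $c\in\Q$. It
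vanishes on the boundary, since $\lambda_{j+2}\lambda_{j+1}$ does
\cite{Faber}. On $\Mbar_{j+2}$, we have
$$
\int\lambda_{j+2}\lambda_{j+1}\kappa_1\kappa_{j-1}
=\Bigl(\frac{(2j+3)(2j+1)}3-1\Bigr)
\int\lambda_{j+2}\lambda_{j+1}\kappa_j\ne0 .
$$
This is a case of Faber's formula \cite{Faber}, proved in
\cite{GetzlerP,Givental}. We may therefore choose $c$ so that $\psi^j\theta$
has degree $0$. As $\kappa_j=\pi^*\kappa_j+\psi^j$, we then have
$$
\deg\kappa_j\theta=(2j+2)\int\lambda_{j+2}\lambda_{j+1}\kappa_j\ne0 .
$$
Graber and Vakil \cite{GV} prove that a tautological $0$-cycle of degree $0$
is rationally trivial. Hence $\psi^j\theta=0$ in characteristic $0$, and by
specialization in every characteristic.

Assume that $f_{j-1}$ has been constructed. The cycle
$$
\sum_{a=0}^{j-1}(-1)^a\,\psi^a\theta\times\psi_1^{j-1-a}f_{j-1}
$$
is killed by $\psi+\psi_1$. Gluing the marked point of the first factor to
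the point $1$ of the second, we obtain an admissible $j$-cycle $e_j$. For
reasons of dimension, only the term $a=0$ contributes to $\deg\kappa_je_j$,
and its contribution is
$\deg\kappa_j\theta\cdot\deg\psi_1^{j-1}f_{j-1}\ne0$.
\end{proof}

\begin{proposition} \label{existence}
Every element of $V_m(T)$ equals $\int y$ for an admissible cycle $y$ on
$\Mbar_{g,1+m}\times T$, for all sufficiently large $g$.
\end{proposition}
\begin{proof}
Taking exterior products with cycles on $T$, we reduce to the case that $T$
is a point. For a partition $\nu$ and integers $a_1,\dots,a_m\ge0$, form the
product of $e_0$, the cycles $e_{\nu_i}$, and $f_{a_1},\dots,f_{a_m}$, in
any fixed order. Evaluate on it a monomial
$\kappa_{\nu'}\psi_1^{b_1}\dots\psi_m^{b_m}$ of the same degree. The result
is zero unless $b_i\le a_i$ for all $i$. If $b=a$, it is zero unless $\nu'$
refines $\nu$, and it is non-zero when $\nu'=\nu$. The matrix of these
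numbers is thus triangular and invertible. Powers of $\sigma_*$ bring any
finite set of these cycles into a common genus.
\end{proof}

In the next three sections, we prove the complementary statement: an
admissible cycle $y$ with $\int y=0$ is killed by a power of $\sigma_*$.

\section{Identifying pairs of points}

Let $g\ge2$ and $k\ge1$. Denote by $B=\CM_g^k$ the stack of smooth curves of
genus $g$ with distinct points $p=p_1,\dots,p_k$ and a non-zero tangent
vector at each. Let $C\to B$ be the universal curve, let
$K=c_1(\omega_{C/B})$, and let $C^m$ be the $m$th fibre power, with
coordinates $c_1,\dots,c_m$. We write $\pi$ for all projections which forget
factors of $C$. The tangent vectors give the relations
\begin{equation} \label{framing}
K\cdot[p_i]=[p_i]\cdot[p_j]=0 , \qquad 1\le i,j\le k .
\end{equation}
The \emph{basic divisors} on $C^m$ are the classes $K_i$,
$\Delta_{ij}=[c_i=c_j]$ and $[c_i=p_j]$. We will calculate modulo the
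subspace
$$
L(B)=A(T)+\pi_*\bigl(K^2\cdot A(C\times T)\bigr)\subset A(B\times T) .
$$

\begin{lemma} \label{degree}
If $\tau$ is a product of more than $m$ basic divisors on $C^m$, then
$\pi_*(\tau\beta)\in L(B)$ for all $\beta\in A(C^m\times T)$.
\end{lemma}
\begin{proof}
Join $i$ to $j$ whenever $\Delta_{ij}$ is a factor of $\tau$. Some connected
component $J$ of this graph accounts for more than $|J|$ factors. The
factors along a spanning tree multiply to the small diagonal of $J$. At
least two factors remain, and on this diagonal each restricts to $\pm K$ or
to some $[p_j]$. By \eqref{framing}, $\tau$ is divisible by $K_i^2$ for
$i\in J$. Now push forward to the $i$th factor, and then to $B$.
\end{proof}

\begin{lemma} \label{descent}
Suppose that the pullback of $\beta\in A(C^r\times T)$ to
$\CM_g^{k+r}\times T$ lies in $L(\CM_g^{k+r})$. If $\tau$ is a product of
$r$ basic divisors, then $\pi_*(\tau\beta)\in L(B)$.
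\end{lemma}
\begin{proof}
The stack $\CM_g^{k+r}$ is a torus bundle, with Chern classes $-K_i$, over
the complement in $C^r$ of the divisors $c_i=c_j$ and $c_i=p_j$. Each of
these divisors is a retract of $C^r$, so any class supported on it is a
multiple of its fundamental class. By the excision sequence,
$$
\beta=t+\pi_*(K_{r+1}^2\beta')+\sum_D D\beta_D ,
$$
where $t\in A(T)$, $\beta'\in A(C^{r+1}\times T)$, and $D$ ranges over the
basic divisors. The class $\pi_*(\tau t)$ is a rational multiple of $t$, and
Lemma \ref{degree} applies to the other terms.
\end{proof}

\subsection{The exponential}
Let $S$ be a smooth stack with a morphism to $B$, and let $C_S$ be the
pullback of $C$. The wreath product $W_j=S_2\wr S_j$ acts on
$C_S^{2j}=(C_S^2)^j$. The exterior product over $S$ makes the product of
coinvariants
$$
\CA(S)=\prod_{j\ge0}A(C_S^{2j})_{W_j}
$$
into a commutative $A(S)$-algebra. We identify a section $s=(a,b)$ of
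$C_S^2\to S$ with its class, and put $o=(p,p)$. For $\zeta\in A^2(C_S^2)$
and $j\ge1$, define
$$
P_j(\zeta)=\pi_*\Bigl(\zeta_0\cdot\prod_{i=1}^j(D_{0i}-o_i)\Bigr)
\in A(C_S^{2j}) .
$$
Here we work on $(C_S^2)^{1+j}$, subscripts label the copies of $C_S^2$, the
class $D_{0i}$ is the diagonal of two copies, and $\pi$ forgets the copy
labelled $0$. The map $P_j$ is linear, and $P_j(s)=(s-o)^j$ for a section
$s$. Put
$$
\Exp(\zeta)=\exp\Bigl(\sum_{j\ge1}\frac{(-1)^{j-1}}{j}P_j(\zeta)\Bigr)
\in\CA(S) .
$$
This operation commutes with base change, is unaffected by exchanging the
two factors of $C_S^2$, and satisfies
\begin{equation} \label{exp}
\Exp(\zeta+\zeta')=\Exp(\zeta)\Exp(\zeta') , \qquad \Exp(s)=1+(s-o) .
\end{equation}
Let $\Delta:C\to C^2$ be the diagonal.

\begin{lemma} \label{polynomial}
Suppose that each of $\zeta_1,\dots,\zeta_l\in A^2(C^2)$ is either a section
or $\Delta_*K$. Then $\Exp(t_1\zeta_1+\dots+t_l\zeta_l)\in\CA(B)$ has only
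finitely many non-zero components, and is a polynomial in $t_1,\dots,t_l$.
\end{lemma}
\begin{proof}
If $S\to B$ is proper, surjective and generically finite, then
$\CA(B)\to\CA(S)$ is injective. Using a level structure, we may thus pass to
a smooth quasi-projective base. There, $K$ is a difference of two
sufficiently ample divisors, which may be chosen to contain no fibre, and so
are finite and flat over the base. They become sums of sections after a
finite base change. By de Jong's theorem \cite{deJong}, we may take the new
base $S$ to be smooth again. By \eqref{exp}, it now suffices to show that
$s-o$ is nilpotent in $\CA(S)$ for each section $s=(a,b)$. Since
$$
s-o=(a-p)\times b+p\times(b-p) ,
$$
it is enough to show that an exterior power over $S$ of $v=a-p$ vanishes.

For a curve over a field, this is the theorem of Voevodsky \cite{Voevodsky}
and Voisin \cite{Voisin} that a cycle algebraically equivalent to zero has a
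vanishing exterior power. Suppose that $v^{\times N}$ is supported over a
non-empty closed subset $S'\subset S$. Applying the theorem at the generic
points of $S'$, we find $N'$ such that $v^{\times N'}$ restricts to zero
over a smooth dense open subset $U$ of $S'$. Then $v^{\times(N+N')}$ is
supported over $S'\setminus U$. Starting from $S'=S$, we reach the empty set
in finitely many steps.
\end{proof}

The curve over $C^r$ has sections $c_1,\dots,c_r$. For
$J\subset\{1,\dots,r\}$, let
$$
\zeta_J=\sum_{i\in J}(c_i,c_i)-\tfrac12\Delta_*K .
$$

\begin{lemma} \label{unit}
For some $r\ge1$, there are homogeneous polynomials $\tau_J$ of degree $r$
in the basic divisors on $C^r$ such that, in $\CA(B)$,
$$
1=\sum_J\pi_*\bigl(\tau_J\Exp(\zeta_J)\bigr) .
$$
\end{lemma}
\begin{proof}
By Lemma \ref{polynomial}, there is an $r\ge1$ such that
$\Exp(\frac12\Delta_*K)$ is a linear combination of products
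$$
P_{j_1}(\Delta_*K)\dots P_{j_l}(\Delta_*K) , \qquad j=j_1+\dots+j_l\le r .
$$
Put $u_i=(c_i,c_i)-o\in\CA(C^r)$. Such a product equals
$\pi_*(\tau u_1\dots u_j)$, where $\tau$ is formed as follows. Divide
$\{1,\dots,j\}$ into blocks of sizes $j_1,\dots,j_l$, take for each block
$K$ times its small diagonal, and multiply by $[c_i=p]$ for each $i>j$. This
is a product of $r$ basic divisors. By \eqref{exp}, $u_1\dots u_j$ is an
alternating sum of the elements $\Exp(\sum_{i\in J}(c_i,c_i))$. Multiply the
resulting formula for $\Exp(\frac12\Delta_*K)$ by $\Exp(-\frac12\Delta_*K)$.
\end{proof}

The next lemma gives the geometric meaning of the exponential.

\begin{lemma} \label{pairing}
Let $\alpha\in A(\Mbar_{g+h,k}\times T)$. There are $A(S)$-linear maps
$$
\<-\>:\CA(S)\to A(S\times T) ,
$$
commuting with base change and with push-forward along $C^r\to B$, with the
following property. Let $\delta\le h$, and let
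$a_1,b_1,\dots,a_\delta,b_\delta$ be sections of $C_S$ disjoint from each
other and from $p_1,\dots,p_k$. If $\varphi:S\to\Mbar_{g+\delta,k}$
classifies the curve obtained by identifying $a_i$ with $b_i$ for each $i$,
then
$$
\Bigl\<\Exp\Bigl(\sum_{i=1}^\delta(a_i,b_i)\Bigr)\Bigr\>
=\varphi^*(\sigma^{h-\delta})^*\alpha .
$$
In particular, $\<1\>$ is the pullback of $(\sigma^h)^*\alpha$.
\end{lemma}
\begin{proof}
Let $F_j=B\times_{\Mbar_{g,k}}\Mbar_{g,k+j}$. There is a proper birational
map $\nu:F_{2h}\to C^{2h}$, and a map $\xi:F_{2h}\to\Mbar_{g+h,k}$ which
identifies $c_{2i-1}$ with $c_{2i}$ for each $i$. The class
$\tilde\alpha=\nu_*\xi^*\alpha$ is invariant under $W_h$. For
$w=(w_j)\in\CA(S)$, put
$$
\<w\>=\sum_{j=0}^h\pi_*\bigl(\tilde\alpha\cdot(w_j\times
o^{\times(h-j)})\bigr) .
$$
The formal properties are clear. Let $s_i=(a_i,b_i)$. Writing
$s_i=(s_i-o)+o$ and using the symmetry of $\tilde\alpha$, we see that
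$\<\prod_i(1+(s_i-o))\>$ is the pullback of $\tilde\alpha$ by the section
$(s_1,\dots,s_\delta,o,\dots,o)$.

To calculate this pullback, we may take $S$ to be the open subset of
$C^{2\delta}$ on which all the points are distinct from each other and from
the $p_i$. It is also open in $F_{2\delta}$. By the projection formula, we
must push forward to $S$ the class
$$
\xi^*\alpha\cdot\prod_{2\delta<i\le2h}\nu^*[c_i=p]
$$
on $F_{2h}|_S$. We claim that on $F_j|_S$, the product over $2\delta<i\le j$
is the class of the following section. Attach to $C_S$ at $p$ a chain of
three-pointed rational curves, carrying in order $c_j,\dots,c_{2\delta+1}$,
with the marked point $p$ on the last of them.

Indeed, $F_{j+1}\to F_j$ is the universal curve, so the inverse image of
this section is the union of $C_S$ and the chain. The line bundle with class
$[c_{j+1}=p]$ is trivial on the chain, because of the tangent vector at $p$,
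and it is $\CO(p)$ on $C_S$. Intersecting with it gives the section for
$j+1$, which proves the claim by induction.

Under $\xi$, the chain becomes a chain of $h-\delta$ copies of a fixed nodal
curve in $\Mbar_{1,2}$. Attaching this curve induces the same map on Chow
groups as $\sigma$, and the lemma follows.
\end{proof}

\section{Nodal curves in $\PP^1\times\PP^1$}

This section is devoted to the proof of the following result.

\begin{proposition} \label{key}
Given $g\ge2$ and $k\ge1$, for all sufficiently large $h$, all $T$, and all
$\alpha\in A(\Mbar_{g+h,k}\times T)$, the pullback of $(\sigma^h)^*\alpha$
to $\CM_g^k\times T$ lies in $L(\CM_g^k)$.
\end{proposition}

Choose $r$ as in Lemma \ref{unit}, and put $l=k+r$ and $B'=\CM_g^l$. Until
the last step of the proof, curves and basic divisors are taken over $B'$.
Fix distinct scalars $y_2,\dots,y_l$. For $d=(d_1,\dots,d_l)$, define
$$
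D_x=d_2p_2+\dots+d_lp_l , \qquad D_y=d_1p ,
$$
and
\begin{equation} \label{double}
\zeta(d)=\tfrac12(D_x\times D_y+D_y\times D_x)
-\Delta_*\bigl(D_x+D_y+\tfrac12K\bigr)\in A^2(C^2) .
\end{equation}

Suppose now that $d_i\ge2g+2l+2$ for all $i$. Let $Y\to B'$ parametrize
pairs of functions $x\in H^0(\CO(D_x))$ and $y\in H^0(\CO(D_y))$ with
expansions
\begin{align*}
x&=t_1+O(t_1^2) , & y&=t_1^{-d_1}(1+O(t_1)) && \text{at $p$,} \\
x&=t_i^{-d_i}(1+O(t_i)) , & y&=y_i+t_i+O(t_i^2) && \text{at $p_i$, $i\ge2$,}
\end{align*}
where $t_i$ is a local coordinate whose differential is dual to the tangent
vector at $p_i$. The choices of $x$, and those of $y$, form a torsor under
the sections of a line bundle of degree at least $2g+3$. Hence $Y$ is an
affine bundle over $B'$, and $A(Y\times T)\cong A(B'\times T)$. Moreover,
$x$ and $y$ may be prescribed arbitrarily on any divisor of degree at most
$4$ in $C^\circ=C\setminus\{p_1,\dots,p_l\}$.

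The map $f=(x,y):C\to\PP^1\times\PP^1$ is an immersion at each $p_i$, and no
other point has the same image as $p_i$. In particular, $f$ is birational
onto its image. Let $Y^\circ\subset Y$ be the open locus on which $f$ is an
immersion and its image has only nodes. The number of nodes is
$$
\delta=(d_1-1)(d_2+\dots+d_l-1)-g .
$$

Let $Z\subset C_Y^2$ be the locus of pairs $(a,b)$ such that $f$ is constant
on the divisor $a+b$. It is cut out by $x(a)-x(b)$, viewed as a section of
$(\CO(D_x)\boxtimes\CO(D_x))(-\Delta)$, and the analogous section formed
from $y$. By the preceding remarks, $Z$ lies over $(C^\circ)^2$, where it is
an affine subbundle of codimension $2$. Therefore
\begin{equation} \label{Z}
[Z]=(D_{x,1}+D_{x,2}-\Delta_{12})(D_{y,1}+D_{y,2}-\Delta_{12})=2\zeta(d) ,
\end{equation}
where the numerical subscripts refer to the factors.

\begin{lemma} \label{Severi}
A class in $A(B'\times T)$ which vanishes on $Y^\circ\times T$ lies in
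$L(B')$.
\end{lemma}
\begin{proof}
The complement of $Y^\circ$ is the union of the images of three stacks which
are proper over $Y$, corresponding to cusps, triple points and tacnodes.
\begin{enumerate}
\item The locus $Z_1\subset C_Y$ on which $dx=dy=0$. Its class is a product
of two linear combinations of basic divisors.
\item The locus $Z_2\subset C_Y^3$ of triples such that $f$ is constant on
$a+b+c$. It is cut out in $Z\times_{B'}C$ by $x(c)-x(a)$ and $y(c)-y(a)$,
viewed as sections of $\CO(D_x-a-b)$ and $\CO(D_y-a-b)$. Its class is
$$
[Z](D_{x,3}-\Delta_{13}-\Delta_{23})(D_{y,3}-\Delta_{13}-\Delta_{23}) .
$$
\item The locus $Z_3\subset Z\times\PP^1$ of points $(a,b,[u:v])$ such that
$ux+vy$ is constant on $2a+2b$. It is cut out by a section of the rank two
bundle $\CO_{\PP^1}(1)\otimes H^0(\CO(-a-b)|_{a+b})$. If $\eta$ is the class
of a point of $\PP^1$, its class is
$$
[Z](\eta+K_1-\Delta_{12})(\eta+K_2-2\Delta_{12}) .
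$$
\end{enumerate}
These loci lie over $C^\circ$, $(C^\circ)^3$ and $(C^\circ)^2\times\PP^1$
respectively. Over each point of these bases, the equations are independent
affine-linear conditions on $(x,y)$, since they involve a divisor of degree
at most $4$. Thus each $Z_i$ is an affine subbundle of the expected
codimension, which justifies the formulas for their classes. It also follows
that every class on $Z_i\times T$ is the pullback of a class $\beta$ on
$C\times T$, $C^3\times T$ or $C^2\times\PP^1\times T$.

By excision, a class vanishing on $Y^\circ\times T$ is therefore a sum of
push-forwards of classes $[Z_i]\beta$. Since $\eta^2=0$, each monomial in
$[Z_1]$, $[Z_2]$ and $[Z_3]$ contains at least $2$, $4$ and $3$ basic
divisors respectively. After pushing forward along $\PP^1$ in the last case,
we may apply Lemma \ref{degree}.
\end{proof}

\begin{lemma} \label{values}
If $d_i\ge2g+2l+2$ for all $i$, and $h\ge\delta$, then
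$\<\Exp(\zeta(d))\>\in L(B')$.
\end{lemma}
\begin{proof}
Let $\tilde Y\to Y^\circ$ be the finite \'etale cover which orders the nodes
and their branches $(a_i,b_i)$. By \eqref{Z}, the pullback of $\zeta(d)$ to
$\tilde Y$ is $\frac12\sum_i((a_i,b_i)+(b_i,a_i))$. By Lemma \ref{pairing},
the pullback of $\<\Exp(\zeta(d))\>$ is thus
$\varphi^*(\sigma^{h-\delta})^*\alpha$, where
$\varphi:\tilde Y\to\Mbar_{g+\delta,k}$ classifies the nodal curve $f(C)$.

Consider the curves in $\PP^1\times\PP^1$ of the same bidegree as $f(C)$
which pass through $(0,\infty)$ and cut the line $x=\infty$ in the divisor
$\sum_{i\ge2}d_i(\infty,y_i)$. They form an affine space, since we may
normalize their equations by fixing the restriction to this line. Let $U$ be
the open subset of integral nodal curves which are smooth at $(0,\infty)$
and at the points $(\infty,y_i)$. The map $\varphi$ factors through $U$, and
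$A(T)\to A(U\times T)$ is surjective.

Hence $\<\Exp(\zeta(d))\>$ agrees with a class in $A(T)$ on
$\tilde Y\times T$, and so also on $Y^\circ\times T$. The result follows
from Lemma \ref{Severi}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
By Lemma \ref{polynomial}, applied to $B'$, the element $\Exp(\zeta(d))$ is
a polynomial in $d$. Let $N$ be its degree, which depends only on $g$ and
$k$. Take $h$ to be at least the largest value of $\delta$ on the grid
$$
2g+2l+2\le d_i\le2g+2l+2+N , \qquad 1\le i\le l .
$$
The polynomial $\<\Exp(\zeta(d))\>$ has degree at most $N$, and by Lemma
\ref{values}, it takes values in $L(B')$ on this grid. By interpolation, it
does so for all $d\in\Q^l$.

For $J\subset\{1,\dots,r\}$, set $d_{k+i}=-1$ for $i\in J$, and set all
other entries of $d$ to zero. By \eqref{double}, $\zeta(d)$ is then the
pullback of $\zeta_J$. Returning to the base $B=\CM_g^k$, Lemmas \ref{unit}
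and \ref{descent} give
$$
\<1\>=\sum_J\pi_*\bigl(\tau_J\<\Exp(\zeta_J)\>\bigr)\in L(B) .
$$
By Lemma \ref{pairing}, the left-hand side is the pullback of
$(\sigma^h)^*\alpha$.
\end{proof}

\section{The graph of $\sigma^h$}

We now iterate Proposition \ref{key} until nothing remains of the unknown
classes in $L(B)$.

\begin{theorem} \label{tautological}
Given $g\ge2$ and $m\ge0$, there is an integer $h$ such that for all $T$ and
all $\alpha\in A(\Mbar_{g+h,1+m}\times T)$,
$$
(\sigma^h)^*\alpha=\sum_\mu\mu\times b_\mu+\psi_p\beta
+\sum_G\xi_{G*}\beta_G
$$
for some classes $b_\mu\in A(T)$, $\beta$ and $\beta_G$. Here $\mu$ ranges
over monomials of $R_m$, and $G$ over stable graphs with one edge.
\end{theorem}
\begin{proof}
Let $X_g^m$ be the $m$th fibre power of $C\setminus\{p\}$ over $\CM_g^1$.
The complement of its diagonals is the bundle of non-zero tangent vectors at
$p$ over $\CM_{g,1+m}$. Define an operator
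$$
Q:A(X_g^{m+1}\times T)\to A(X_g^m\times T) , \qquad
Q\beta=\pi_*(K_{m+1}^2\bar\beta) ,
$$
where $\bar\beta$ is any extension of $\beta$ across the divisor
$c_{m+1}=p$. By \eqref{framing}, the choice does not matter. We call $Q$,
and multiplication by the classes $K_i$ and $\Delta_{ij}$, the
\emph{elementary operators}. A class on $X_g^m\times T$ is
\emph{tautological} if it is a polynomial in the classes $K_i$,
$\Delta_{ij}$ and $\pi_*K^{j+1}$ with coefficients in $A(T)$. The elementary
operators preserve tautological classes.

Step 1: We define a specialization map
$$
s:A(X_{g+1}^m\times T)\to A(X_g^m\times T) .
$$
Enlarge $\CM_{g+1}^1$ to a stack $B^+$ by allowing unions of a smooth curve
of genus $g$ and a smooth curve of genus $1$ containing $p$. These form a
smooth divisor. The map $\sigma$ sends $\CM_g^1$ into this divisor, and the
tangent vector at $p$ trivializes the pullback of its normal bundle. Let
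$X^+$ be the $m$th fibre power over $B^+$ of the universal curve with the
node and $p$ removed. It is smooth over $B^+$, and $\sigma$ lifts to a map
$X_g^m\to X^+$. To define $s\beta$, extend $\beta$ to $X^+\times T$ and pull
back. The triviality of the normal bundle shows that the result is
independent of the extension.

The same reasoning shows that if $\beta$ agrees off the diagonals with a
class $\alpha$ on $\Mbar_{g+1,1+m}\times T$, then $s\beta$ agrees there with
$\sigma^*\alpha$.

Clearly $s$ commutes with multiplication by $K_i$ and $\Delta_{ij}$. It also
commutes with $Q$. Indeed, the pullback of the universal curve of $B^+$ is
$C\cup E$. The square of its relative dualizing class is zero on the
constant component $E$, and is $(K+[p])^2=K^2$ on $C$.

Step 2: Let $h$ be large enough for Proposition \ref{key} with $k=1+m$, and
let $\beta\in A(X_{g+h}^m\times T)$. Off the diagonals, $\beta$ is the
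pullback of a class on $\Mbar_{g+h,1+m}\times T$. Hence the pullback of
$s^h\beta$ to $\CM_g^{1+m}\times T$ lies in $L(\CM_g^{1+m})$. Excision, as
in the proof of Lemma \ref{descent}, gives
\begin{equation} \label{step}
s^h\beta=t+Q\beta'+\sum_iK_i\beta_i+\sum_{i<j}\Delta_{ij}\beta_{ij} ,
\qquad t\in A(T) .
\end{equation}

Step 3: We claim that given $g$, $m$ and $N$, for all large $h$, every class
$s^h\beta\in A(X_g^m\times T)$ is the sum of a tautological class and of
classes in the images of composites of $N$ elementary operators. The bound
on $h$ is independent of $T$.

This is trivial for $N=0$. Suppose that $h'$ works for both $(g,m,N-1)$ and
$(g,m+1,N-1)$. Apply \eqref{step} in genus $g+h'$, and then apply $s^{h'}$,
which commutes with the elementary operators by Step 1. The claim follows.

Step 4: Consider a composite of $N$ elementary operators with target
$A(X_g^m\times T)$, of which $i$ equal $Q$. It is given by extending a class
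to $C^{m+i}\times T$, multiplying by a class in $A^{N+i}(C^{m+i})$, and
pushing forward. It therefore vanishes if $N>\dim X_g^m$. For such $N$, Step
3 shows that the image of $s^h$ consists of tautological classes.

Now choose $\beta$ to agree with $\alpha$ off the diagonals. We find that
$(\sigma^h)^*\alpha$ has the form $\sum\mu\times b_\mu$ on the bundle of
non-zero tangent vectors at $p$ over $\CM_{g,1+m}\times T$. The theorem
follows by excision.
\end{proof}

Since $h$ does not depend on $T$, we are free to take $T=\Mbar_{g+h,1+m}$,
and $\alpha$ to be the diagonal. Theorem \ref{tautological} is then a
decomposition of the graph of $\sigma^h$.

\begin{corollary} \label{uniqueness}
With $h$ as in Theorem \ref{tautological}, every admissible cycle $y$ on
$\Mbar_{g,1+m}\times T$ with $\int y=0$ satisfies $\sigma^h_*y=0$.
\end{corollary}
\begin{proof}
Let the decomposition of the graph act on $y$ as a correspondence. The terms
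$\psi_p\beta$ and $\xi_{G*}\beta_G$ give zero, since $y$ is admissible.
There remains $\sum_\mu b_\mu\times\pr_{T*}(\mu\cdot y)$, which vanishes by
hypothesis.
\end{proof}

\section{The sum over rooted graphs}

It remains to deduce Theorem \ref{main} from Proposition \ref{existence} and
Corollary \ref{uniqueness}.

\subsection{Injectivity}
Let $z\in A(\Mbar_{g,1+n}\times T)$ satisfy $I(z)=0$. Replacing $z$ by
$\sigma_*z$, we may assume that $\psi_pz=0$. Write
$z_\Gamma=\xi_\Gamma^*z$. By Lemma \ref{shift}, further applications of
$\sigma_*$ act on each $z_\Gamma$ by $\sigma_*$, and produce no new non-zero
$z_\Gamma$. Thus only a finite set of rooted graphs is involved, which
depends only on $g$ and $n$. After applying $\sigma_*$ twice more, we may
assume that all of their roots have genus at least $2$.

We treat these graphs in order of decreasing depth. Suppose that
$z_{\Gamma'}=0$ whenever $\Gamma'$ is deeper than $\Gamma$. Degenerate the
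root of $\Gamma$ by inserting one edge, and then contract all edges which do
not meet the vertex carrying $p$. The result is a deeper rooted graph
$\Gamma'$, and the restriction of $\xi_\Gamma$ to this boundary divisor
factors through $\xi_{\Gamma'}$. Hence $z_\Gamma$ is an admissible cycle on
$\Mbar_{g_0,1+m}\times(T_\Gamma\times T)$. Since
$\int z_\Gamma=I_\Gamma(z)=0$, Corollary \ref{uniqueness} shows that
$z_\Gamma$ is killed by a power of $\sigma_*$ which depends only on $g_0$
and $m$. We apply this power to $z$ and continue.

The last graph to be treated has no edges, and for it $z_\Gamma=z$. This
proves that $I$ is injective, together with the last assertion of the
theorem.

\subsection{Surjectivity}
Fix $\Gamma$, and let $V=V_{m(\Gamma)}(T_\Gamma\times T)$. This is a module
over $R_{m(\Gamma)}\otimes A(T_\Gamma)$, and $y\mapsto\int y$ is a map of
modules. The Euler class of the normal bundle of $\xi_\Gamma$ is
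$$
\varepsilon_\Gamma=\prod_{\text{edges}}(-\psi-\psi') .
$$
We first show that it acts surjectively on $V$. Each edge meets the root, so
each factor has the form $-(\psi_i+\psi')$, where $\psi_i$ is a generator of
$R_{m(\Gamma)}$, and $\psi'$ is either a different generator or a class on
$T_\Gamma$. Define $\iota:V\to V$ by $(\iota w)(\psi_i\mu)=w(\mu)$, with
$(\iota w)(\mu)=0$ on monomials not divisible by $\psi_i$. Then
$\psi_i\iota=1$, while $\psi'$ commutes with $\iota$ and is locally
nilpotent. Hence $\sum_{a\ge0}(-\psi')^a\iota^{a+1}$ is a right inverse of
$\psi_i+\psi'$.

Now let $w\in V^{\Aut(\Gamma)}$. By Proposition \ref{existence}, there is an
admissible cycle $y$ on $\Mbar_{g_0,1+m}\times(T_\Gamma\times T)$ such that
$$
\textstyle\varepsilon_\Gamma\int y=w/|\Aut(\Gamma)| .
$$
Put $z=\xi_{\Gamma*}y$. Since $\psi_pz=0$, only graphs $\Gamma'$ which occur
in the genus of $z$ can have $I_{\Gamma'}(z)\ne0$.

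Calculate $\xi_{\Gamma'}^*z$ by the intersection formula. As $y$ is
admissible, a graph $H$ contributes only if the root of $\Gamma$ does not
degenerate in $H$. The root of $\Gamma'$ is then obtained by contracting a
subgraph of $H$ which contains the root of $\Gamma$. If this subgraph has an
edge, $\Gamma'$ has smaller depth than $\Gamma$. If it has none, the edges
surviving in $\Gamma$ and in $\Gamma'$ are the same, namely those at the
root, and so $\Gamma'\cong H\cong\Gamma$. The terms of this kind are indexed
by $\Aut(\Gamma)$, and they give $I_\Gamma(z)=w$.

Thus $I(z)$ equals $w$ plus terms of smaller depth. Induction on the depth
shows that $I$ is surjective, and Theorem \ref{main} is proved. \qed

\end{document}
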